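# A polynomial gain in Erdős's sum-free subset problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of $N$ positive integers contains a sum-free subset of size at least $N/3+N^{1/62-o(1)}$. For sets of nonzero integers we obtain the exponent $1/92$. The best previous bound was $N/3+c\sqrt{\log N}$. The proof uses dissociated sets to obtain a large sieve inequality that does not depend on the length of an interval containing the set.

## 1. Introduction

A set is *sum-free* if it contains no solution of $x+y=z$. Let $f(N)$ be the largest integer such that every set of $N$ positive integers has a sum-free subset of size $f(N)$.

For $x\in\mathbb T=\mathbb R/\mathbb Z$, the set
$$A_x=\{a\in A: ax\in(1/3,2/3)\}$$
is sum-free. By averaging over $x$, Erdős [6] proved in 1965 that $f(N)\ge N/3$. The subsequent lower bounds are as follows.

| Authors | Lower bound for $f(N)-N/3$ |
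|---|---|
| Alon and Kleitman [1], 1990 | $1/3$ |
| Bourgain [4], 1997 | $2/3$, for $N\ge3$ |
| Bedert [2], 2025 | $c\log\log N$ |
| Han and Zhong [7], 2026 | $c\sqrt{\log N}$ |

In the other direction, Eberhard, Green and Manners [5] proved that $f(N)-N/3=o(N)$, and Zhang [11] improved this to $O(N/\log N)$. Estimating $f(N)$ is Erdős Problem 792. These results leave open whether the excess over $N/3$ grows logarithmically, like a power of $N$, or at an intermediate rate. We show that it grows like a power.

**Theorem 1.** *Let $0<\eta<1/62$. There is $c_\eta>0$ such that every set $A$ of $N$ positive integers satisfies*
$$\max_{x\in\mathbb T}|A_x|\ \ge\ \frac N3+c_\eta N^{\eta}.$$
*For $0<\eta<1/92$, the same holds for every set of $N$ nonzero integers.*

In particular, $\log(f(N)-N/3)\asymp\log N$ for large $N$. We have not optimised the exponents, and we do not determine the exact order of $f(N)-N/3$.

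### Method and credits

Our use of dissociation has a parallel in Ramaré's paper [8]. He uses dissociation and Rudin's inequality to prove large sieve inequalities governed by the size of the support of a function. He treats arithmetic weights by enveloping them in nonnegative functions with controlled Fourier expansions. His bounds still contain the logarithm of the ambient length, which is unbounded in our problem. Our dissociated sets are $\{m/p\}$, with $m$ fixed and $p$ running over primes.

We use four ideas from elsewhere.

- Alon and Kleitman [1] used the fact that the middle third of $\mathbb Z/p\mathbb Z$ has density $1/3+1/(3p)$ when $p\equiv2\pmod3$.
- Bourgain [4] introduced the Fourier expansion and the Möbius sieve of Section 2.
- Bedert [2] applied Rudin's inequality to this problem, as in Lemma 4.
- Bedert [3] used the inequality $|\widehat{1_B}|\le|\widehat{1_B}|*|\widehat{1_B}|$ in his work on Chowla's cosine problem.

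The aim is to show that the Alon–Kleitman gain survives when $p$ is smaller than $N$ by a power of $N$. It could be cancelled by the other harmonics of the middle third. Our large sieve inequality (Proposition 6) shows that the low harmonics cannot do this. If the high harmonics do, then $A\cup-A$ is fairly dense in a very long arithmetic progression (Section 6). We then choose a second random dilation, adapted to that progression, for which the high harmonics are negligible too (Section 7).

Apart from standard estimates for primes and divisors, the only external result we need is Rudin's inequality.

## 2. Set-up

Write $e(x)=e^{2\pi ix}$. Integrals are over $\mathbb T$ unless stated otherwise, and $c_m(F)=\int F(x)e(-mx)\,dx$. For a finitely supported function $v$ on $\mathbb Z$, put
$$\hat v(x)=\sum_m v(m)e(mx),\qquad \|v\|_W=\int|\hat v|.$$
We use two elementary properties of this norm.

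- **(W1)** $\|vv'\|_W\le\|v\|_W\|v'\|_W$, because $\widehat{vv'}=\hat v*\widehat{v'}$.
- **(W2)** For an integer $q\ge1$, the functions $v1_{q\mathbb Z}$ and $b\mapsto v(qb)$ have the same norm, and it is at most $\|v\|_W$. Indeed, $\widehat{v1_{q\mathbb Z}}$ is an average of translates of $\hat v$.

Let $A$ be a set of $N$ nonzero integers. Put $r=1$ for the first assertion of Theorem 1 and $r=2$ for the second. Fix $0<\eta<1/(32+30r)$ and set
$$K=N^\eta,\qquad X=N^{1/(32+30r)},\qquad Z=N^4 .$$

The function $|A_x|$ has mean $N/3$ and vanishes near $x=0$, so its maximum is at least $(N+1)/3$. We may therefore suppose that $N$ is large in terms of $\eta$. **We assume from now on that**
$$|A_x|\le N/3+K/4\quad\text{for all }x, \tag{1}$$
and derive a contradiction.

We write $U\lesssim V$ if $U\le C_\delta N^\delta V$ for every $\delta>0$, where $C_\delta$ depends only on $\delta$ and $\eta$. Since $K/X$ is a fixed negative power of $N$, an inequality $U\lesssim (K/X)U+V$ implies $U\lesssim V$.

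Put
$$u=1_A+1_{-A},\qquad S=A\cup-A,\qquad T=A\cap-A,$$
so that $u=1_S+1_T$ and $\sum u=2N$. Let $\chi$ be the nonprincipal character modulo $3$, and let
$$\varphi(x)=\sum_{k\ge1}\frac{\chi(k)}k\cos(2\pi kx).$$
Away from the two jumps, $\varphi=\frac{\pi}{\sqrt3}\big(\frac13-1_{(1/3,2/3)}\big)$. In particular $|\varphi|\le2$.

We shall need to restrict Fourier series to the multiples of an integer $n\ge1$. Every integer is uniquely of the form $bn/d$ with $d\ge1$, $d\mid n$ and $\gcd(b,d)=1$. Define
$$v_n(b)=\sum_{d\mid n}\frac{\chi(d)}d\,u(bn/d)\,1_{\gcd(b,d)=1}. \tag{2}$$
Then $v_1=u$. Each $v_n$ is real and even, with $v_n(0)=0$ and $\sum|v_n|\le2N$. Put
$$G_n(x)=\sum_b v_n(b)\varphi(bx)=\sum_{k\ge1}\frac{\chi(k)}k\hat v_n(kx),\qquad g_n=G_n+K. \tag{3}$$
Series of this kind converge in $L^2$. Identities and inequalities involving them are understood almost everywhere.

**Lemma 2.** *For every $n\ge1$ we have $0\le g_n\le5N$ and $\int g_n=K$. Also $c_m(g_n)=c_{nm}(g_1)$ for all $m$.*

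*Proof.* We have $G_1(x)=\frac{2\pi}{\sqrt3}(N/3-|A_x|)$, so (1) gives $0\le g_1\le5N$. Clearly $\int g_1=K$.

Suppose that $d\mid n$ and $\gcd(b,d)=1$. Then
$$\frac1n\sum_{l=0}^{n-1}\varphi\Big(\frac{b(x+l)}d\Big)=\sum_{d\mid k}\frac{\chi(k)}k\cos\frac{2\pi kbx}d=\frac{\chi(d)}d\varphi(bx).$$
Multiplying by $u(bn/d)$ and summing over $b,d$ gives
$$g_n(x)=\frac1n\sum_{l=0}^{n-1}g_1\Big(\frac{x+l}n\Big).$$
All the assertions follow. ∎

Call a probability density $\sigma$ on $\mathbb T$ *admissible* if $\sigma\le N^2$. Such a density has $\|\sigma\|_2\le N$. If $|\theta_k|\le1$, then Parseval's identity and the triangle inequality give
$$\Big\|\sum_{k>Z}\frac{\theta_k}k\hat v_n(kx)\Big\|_2\le\sum_b|v_n(b)|\,Z^{-1/2}\le \frac2N.$$
Thus, for admissible $\sigma$,
$$\int\Big|\sum_{k>Z}\frac{\theta_k}k\hat v_n(kx)\Big|\,\sigma(x)\,dx\le2. \tag{4}$$

The next lemma envelops $|\hat v_n|$ by dilates of the nonnegative function $g_n$.

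**Lemma 3.** *For every $n\ge1$ and every admissible $\sigma$, there is an integer $q\ge1$ such that*
$$\int|\hat v_n|\,\sigma\ \lesssim\ K+\int g_n(qy)\sigma(y)\,dy .$$
*Consequently,*
$$\|v_n\|_W\lesssim K,\qquad \|1_S\|_W+\|1_T\|_W\lesssim K^r. \tag{5}$$

*Proof.* Let $D$ be the product of the primes up to $Z$. By (3) and Möbius inversion,
$$\sum_{q\mid D}\frac{\mu(q)\chi(q)}qG_n(qy)=\hat v_n(y)+\sum_{\substack{k>Z\\ \gcd(k,D)=1}}\frac{\chi(k)}k\hat v_n(ky).$$
Now use $|G_n|\le g_n+K$, the bound (4), and Mertens's estimate $\sum_{q\mid D}1/q=O(\log N)$. This proves the first assertion. Taking $\sigma=1$ gives $\|v_n\|_W\lesssim K$.

If $r=1$, then $1_S=u$ and $T$ is empty. If $r=2$, use (W1) and the identities $1_S=(3u-u^2)/2$ and $1_T=(u^2-u)/2$. ∎

## 3. Two consequences of dissociation

A finite set $\Lambda$ is *dissociated* if $\sum_\lambda\epsilon_\lambda\lambda=0$, with all $\epsilon_\lambda\in\{0,\pm1\}$, forces all $\epsilon_\lambda=0$. Rudin's inequality (see [10, Lemma 4.33]) gives an absolute constant $C$ such that, for dissociated $\Lambda\subset\mathbb Z$ and real $s\ge2$,
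$$\|\widehat{1_\Lambda}\|_s\le C\sqrt{s|\Lambda|}.$$

**Lemma 4.** *If $\Lambda\subset\mathbb Z$ is dissociated and $a+\Lambda\subset S$ for some $a\in\mathbb Z$, then $|\Lambda|\lesssim K^2$.*

*Proof.* Let $s=\log(2N)$ and $1/s+1/s'=1$. Since $\|\hat u\|_\infty\le2N$ and $\|u\|_W\ge1$,
$$\|\hat u\|_{s'}\le\|u\|_W^{1/s'}(2N)^{1/s}\le 3\|u\|_W\lesssim K.$$
By the inequalities of Hölder and Rudin,
$$|\Lambda|\le\sum_{\lambda\in\Lambda}u(a+\lambda)\le\int|\hat u|\,|\widehat{1_\Lambda}|\lesssim K|\Lambda|^{1/2}.\qquad∎$$

Our source of dissociation is the following fact about distinct primes $p$ and integers $b_p$. It is seen by clearing denominators.
$$\sum_p\frac{b_p}p=0\quad\Longrightarrow\quad p\mid b_p\ \text{ for every }p. \tag{6}$$

For real $\xi$, define
$$\rho(\xi)=\frac1{|S|}\sum_{a\in S}1_S(a+\xi).$$
This function is even and nonnegative, and it vanishes outside $\mathbb Z$. The next lemma is a Chang-type bound for popular differences, of the kind proved by Shkredov and Yekhanin [9].

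**Lemma 5.** *For every integer $m\ne0$ and every finite set $\mathcal P$ of odd primes,*
$$\sum_{p\in\mathcal P}\rho(m/p)\le4\log_2|S|+4 .$$

*Proof.* Call the sum $\Delta$. We may suppose $\Delta\ge4$. Join two elements of $S$ if they differ by $\pm m/p$ for some $p\in\mathcal P$. This graph has $\Delta|S|$ edges. Repeatedly deleting vertices of degree less than $\Delta$ therefore leaves a nonempty subgraph of minimum degree at least $\Delta$.

Let $\ell=\lfloor\Delta/4\rfloor$. Fix a vertex of the subgraph, and count the walks of length $\ell$ from it that stay in the subgraph and use distinct primes. Each prime accounts for at most two edges at a vertex. Each step thus has at least $\Delta-2\ell\ge2\ell$ choices, so there are at least $(2\ell)^\ell$ walks.

Apply (6) with $|b_p|\le2<p$. It shows that two such walks with the same endpoint use the same signed steps, up to order. Hence $|S|\ge(2\ell)^\ell/\ell!\ge2^\ell$, which proves the lemma. ∎

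## 4. A large sieve inequality with no ambient length

A random point $x\in\mathbb T$ is *$\varepsilon$-biased* if $|\mathbb E\,e(mx)|\le\varepsilon$ for all integers $m\ne0$. In that case $kx$ is also $\varepsilon$-biased for every integer $k\ge1$.

If $F_1,F_2\in L^2(\mathbb T)$ are nonnegative, then $F_1*F_2$ is continuous and has an absolutely convergent Fourier series. By Cauchy–Schwarz and Parseval, an $\varepsilon$-biased point satisfies
$$\mathbb E\,(F_1*F_2)(x)\le\|F_1\|_1\|F_2\|_1+\varepsilon\|F_1\|_2\|F_2\|_2. \tag{7}$$

Applied directly, (7) bounds $\mathbb E|\widehat{1_B}(x)|$ by $\|1_B\|_W^2+\varepsilon|B|$. The term $\varepsilon|B|$ is too large for us. Truncation improves it by a power.

**Proposition 6.** *Let $B\subset\mathbb Z$ be finite, let $M\ge\max(1,\|1_B\|_W)$, and let $x$ be $\varepsilon$-biased. Then for every $t>0$,*
$$\mathbb E\min\big(|\widehat{1_B}(x)|,t\big)\le3\varepsilon M|B|^{2/3}t^{1/3}+3M^3 .$$

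*Proof.* We may suppose $b=|B|\ge1$. Put $h=|\widehat{1_B}|$ and $H=h*h$. Then $h\le b$, $\|h\|_1\le M$ and $\|h\|_2^2=b$. Since $1_B^2=1_B$, we also have $h\le H$.

Let $\theta=b^{2/3}t^{1/3}$ and $\Gamma=\{y:h(y)>\theta\}$. Put $h_0=h1_{\mathbb T\setminus\Gamma}$ and $J=(h1_\Gamma)*h$. Then $h\le H\le h_0*h_0+2J$, and so
$$\min(h,t)\le h_0*h_0+2\min(J,t). \tag{8}$$
Since $\|h_0\|_2^2\le\theta M$, inequality (7) gives
$$\mathbb E\,(h_0*h_0)(x)\le M^2+\varepsilon M\theta. \tag{9}$$

We next find a majorant for $\min(J,t)$. Fix $w\in\mathbb T$. Using $h\le h*h$ once more,
$$J(w)=\int_\Gamma h(y)h(w-y)\,dy\le\int h(z)I(z)\,dz,$$
where
$$I(z)=\int_\Gamma h(y-z)h(w-y)\,dy.$$
Extending this integral to $\mathbb T$ gives $I(z)\le H(w-z)$. Put $\kappa=b/\theta$. For $y\in\Gamma$ we have $h(y-z)\le b\le\kappa h(y)$, so also $I(z)\le\kappa J(w)$. Therefore
$$J(w)\le\int h(z)\min\big(\kappa J(w),H(w-z)\big)\,dz. \tag{10}$$

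Let $\Psi=\min(\kappa t,H)$. If $J(w)\le t$, then (10) gives $J(w)\le(h*\Psi)(w)$. If $J(w)>t$, then multiplying (10) by $t/J(w)$ gives $t\le(h*\Psi)(w)$. Thus
$$\min(J,t)\le h*\Psi .$$
Now $\|\Psi\|_1\le M^2$ and $\|\Psi\|_2^2\le\kappa tM^2$. Since $b\kappa t=\theta^2$, inequality (7) gives
$$\mathbb E\min(J(x),t)\le M^3+\varepsilon M\theta .$$
Combining this with (8) and (9) proves the proposition. ∎

**Corollary 7.** *If $x$ is $\varepsilon$-biased, then for all $n\ge1$ and $t>0$,*
$$\mathbb E\min\big(|\hat v_n(x)|,t\big)\lesssim\varepsilon K^rN^{2/3}t^{1/3}+K^{3r}.$$

*Proof.* For $d\mid n$, let $S_d=\{b:bn/d\in S,\ \gcd(b,d)=1\}$, and define $T_d$ in the same way. Put $N_d=|S_d|+|T_d|$. Then
$$v_n=\sum_{d\mid n}\frac{\chi(d)}d(1_{S_d}+1_{T_d}),\qquad \sum_{d\mid n}N_d=2N.$$
Since $1_{\gcd(b,d)=1}=\sum_{q\mid d}\mu(q)1_{q\mid b}$, property (W2) and (5) give
$$\|1_{S_d}\|_W+\|1_{T_d}\|_W\lesssim\tau(d)K^r,$$
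where $\tau$ is the divisor function. Moreover,
$$\min(|\hat v_n|,t)\le\sum_{d\mid n}\frac1d\Big(\min(|\widehat{1_{S_d}}|,td)+\min(|\widehat{1_{T_d}}|,td)\Big).$$
By Proposition 6, the expectation in the statement is
$$\lesssim\varepsilon K^rt^{1/3}\sum_{d\mid n}\tau(d)d^{-2/3}N_d^{2/3}+K^{3r}\sum_{d:\,N_d>0}\frac{\tau(d)^3}d .$$
By Hölder's inequality, the first sum is at most $(2N)^{2/3}\big(\sum_{d\ge1}\tau(d)^3d^{-2}\big)^{1/3}=O(N^{2/3})$. The second sum has at most $2N$ terms. For $0<\delta<1$, the divisor bound shows that it is $O_\delta\big(\sum_{d\le2N}d^{\delta-1}\big)=O_\delta(N^\delta)$. ∎

## 5. The main inequality

Let $N^{1/2}\le P\le N$, and let $\mathcal P$ be the set of primes $p\equiv2\pmod3$ in $(P,2P]$. The prime number theorem in arithmetic progressions gives $|\mathcal P|\gg P/\log N$.

A *test pair at scale $P$* is a random pair $(p,x)\in\mathcal P\times\mathbb T$ with two properties:

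1. conditionally on each value of $p$, the point $x$ has an admissible density;
2. unconditionally, $x$ is $(\log N)^3/P$-biased.

**Proposition 8.** *Let $(p,x)$ be a test pair at scale $P$, and let $\mathcal E$ be any event on the same probability space. For $n\ge1$ and $1\le Q\le P$,*
$$\frac1P\,\mathbb E\big[1_{\mathcal E}\,g_n(px)\big]\ \lesssim\ K^r\frac NP\Big(\frac QP\Big)^{1/3}+K^{3r}+\Sigma, \tag{11}$$
*where*
$$\Sigma=\sum_{Q<k\le Z}\frac1k\,\mathbb E\big[1_{\mathcal E}\,1_{p\nmid k}\,|\hat v_n(kx)|\big].$$

*Proof.* Since $\chi(p)=-1$, the terms of (3) with $p\mid k$ sum to $-G_n(px)/p$. Hence
$$\frac1pG_n(px)=-G_n(x)+\sum_{p\nmid k}\frac{\chi(k)}k\hat v_n(kx).$$
By property 1, this identity and the bounds of Lemma 2 hold almost surely. Let $R$ be the part of the sum with $k>Z$. Then $\mathbb E|R|\le2$, by (4) applied for each $p$. As $-G_n(x)\le K$, we obtain
$$\frac{g_n(px)}p\le2K+\sum_{k\le Q}\frac{|\hat v_n(kx)|}k+\sum_{\substack{Q<k\le Z\\p\nmid k}}\frac{|\hat v_n(kx)|}k+|R|. \tag{12}$$

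The left side is at most $t=5N/P$, and every term on the right is nonnegative. So (12) remains true when each term with $k\le Q$ is replaced by its minimum with $t$. By Corollary 7, these truncated terms have total expectation
$$\sum_{k\le Q}\frac1k\,\mathbb E\min\big(|\hat v_n(kx)|,kt\big)\lesssim\sum_{k\le Q}\frac1k\Big(\frac{K^r}PN^{2/3}(kt)^{1/3}+K^{3r}\Big)\lesssim K^r\frac NP\Big(\frac QP\Big)^{1/3}+K^{3r}.$$
Multiply the truncated form of (12) by $1_{\mathcal E}$, take expectations, and use $p\le2P$. ∎

## 6. First application: a long progression

**Proposition 9.** *There are integers $a$ and $n\ge1$, and a real number $L$ with $X^{28+24r}\le L\le N^{3/2}$, such that*
$$\#\{k\in\mathbb Z:|k|\le L/2,\ a+kn\in S\}\gtrsim L/K^3 .$$

*Proof.* Take
$$P=X^{31+27r},\qquad Q=X^{28+24r}.$$
Then $N/P=X^{1+3r}$ and $(Q/P)^{1/3}=X^{-1-r}$.

**Step 1: a test pair.** The function $\sigma=|\widehat{1_S}|^2/|S|$ is a probability density bounded by $2N$, and $c_m(\sigma)=\rho(m)$. By Parseval and Cauchy–Schwarz,
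$$2N=\sum_m u(m)1_S(m)\le\int|\hat u|\,|\widehat{1_S}|\le\|u\|_W^{1/2}\Big(|S|\int|\hat u|\,\sigma\Big)^{1/2}.$$
Hence $\int|\hat u|\,\sigma\gtrsim N/K$. Since $N/K$ exceeds $K$ by a power of $N$, Lemma 3 gives an integer $q\ge1$ with
$$\int g_1(qy)\sigma(y)\,dy\gtrsim N/K .$$

Choose $p$ uniformly from $\mathcal P$. Given $p$, choose $z\in\mathbb T$ with density $\sigma(pz)$, and put $x=qz$. Given $p$, the density of $x$ is at most $2N$, and
$$\mathbb E[e(mx)\mid p]=\rho(qm/p). \tag{13}$$
By Lemma 5, $x$ is $O((\log N)^2/P)$-biased, so $(p,x)$ is a test pair. The point $pz$ has density $\sigma$, and therefore $\mathbb E\,g_1(px)\gtrsim N/K$.

Apply Proposition 8 to $g_1$, with $\mathcal E$ the whole space. The first two terms on the right of (11) equal
$$\Big(\frac KX\Big)^{1+r}\frac N{KP}\qquad\text{and}\qquad\Big(\frac KX\Big)^{1+3r}\frac N{KP}.$$
Both are negligible, so
$$\Sigma\gtrsim\frac N{KP}. \tag{14}$$

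**Step 2: the meaning of (14).** Since $u=u1_S$, we have $|\hat u|\le\Phi$, where $\Phi=|\hat u|*|\widehat{1_S}|$. This majorant satisfies
$$c_0(\Phi)\lesssim K^{1+r},\qquad\sum_m|c_m(\Phi)|\le\|\hat u\|_2\|\widehat{1_S}\|_2\le3N.$$
For integers $m\ne0$, put
$$\Theta(m)=\sum_{p\in\mathcal P}\ \sum_{\substack{Q<k\le Z\\p\nmid k}}\frac{\rho(km/p)}k .$$
Replace $|\hat u(kx)|$ by $\Phi(kx)$ in $\Sigma$, expand in Fourier series, and use (13). This gives
$$\Sigma\le c_0(\Phi)\sum_{k\le Z}\frac1k+\frac1{|\mathcal P|}\sum_{m\ne0}|c_m(\Phi)|\,\Theta(qm)\lesssim K^{1+r}+\frac NP\max_{m\ne0}\Theta(m).$$
The term $K^{1+r}\le K^{3r}$ is again negligible. By (14), some $m\ne0$ has $\Theta(m)\gtrsim1/K$. Since $\rho$ is an average over $S$, some $a\in S$ satisfies
$$\sum_{p\in\mathcal P}\ \sum_{\substack{Q<k\le Z\\p\nmid k}}\frac{1_S(a+km/p)}k\gtrsim\frac1K. \tag{15}$$

**Step 3: few primes contribute.** For each $p$ whose inner sum in (15) is nonzero, choose $k_p$ with $p\nmid k_p$ and $a+k_pm/p\in S$. Then $k_pm/p$ is an integer, so $p\mid m$. By (6), the integers $k_pm/p$ are distinct and form a dissociated set. Lemma 4 shows that there are $\lesssim K^2$ such primes.

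For one of these primes, the nonzero integer $n_0=m/p$ therefore satisfies
$$\sum_{Q<k\le Z}\frac{1_S(a+kn_0)}k\gtrsim K^{-3}.$$
Splitting into $O(\log N)$ dyadic ranges, we find $L_0\ge Q$ such that $a+kn_0\in S$ for $\gtrsim L_0/K^3$ integers $k\in(L_0,2L_0]$.

Take $L=4L_0$ and $n=|n_0|$. Since $|S|\le2N$, we have $L\lesssim K^3N$. In particular $L\le N^{3/2}$. ∎

## 7. Second application: the contradiction

For real $V>0$, let
$$\omega_V(\xi)=\frac{\sin^2(\pi V\xi)}{\pi^2V\xi^2}$$
be the Fejér probability density on $\mathbb R$. It satisfies $\int_{\mathbb R}\omega_V(\xi)e(s\xi)\,d\xi=(1-|s|/V)_+$. Its reduction modulo $1$ is the probability density
$$F_V(y)=\sum_{k\in\mathbb Z}(1-|k|/V)_+\,e(ky)\le2V+1 .$$

**Step 1: moving to the progression.** Let $a,n,L$ be as in Proposition 9. The density $F_L(ny)$ is admissible, and
$$\int|\hat u(y)|F_L(ny)\,dy\ge\Big|\int\hat u(y)e(-ay)F_L(ny)\,dy\Big|=\sum_k\Big(1-\frac{|k|}L\Big)_+u(a+kn)\gtrsim\frac L{K^3}.$$
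Since $L/K^3$ exceeds $K$ by a power of $N$, Lemma 3 gives an integer $q\ge1$ with
$$\int g_1(qy)F_L(ny)\,dy\gtrsim L/K^3 .$$

Put $n'=n/\gcd(n,q)$, $q'=q/\gcd(n,q)$ and $L'=L/q'\le L$. The integral $\int g_1(qy)e(kny)\,dy$ vanishes unless $k=q'm$ for an integer $m$. In that case it equals $c_{-n'm}(g_1)$, which is $c_{-m}(g_{n'})$ by Lemma 2. Consequently
$$\int g_{n'}F_{L'}=\int g_1(qy)F_L(ny)\,dy\gtrsim L/K^3. \tag{16}$$

**Step 2: a new test pair.** Now take
$$P=X^{25+21r},\qquad Q=X^4,$$
and let $\mathcal P$ be the corresponding set of primes. Choose $p$ uniformly from $\mathcal P$, and then $j$ uniformly from $\{0,\dots,p-1\}$. Independently, choose $\beta\in\mathbb R$ with density $\omega_{L'}$. Put
$$x=\frac{j+\beta}p\bmod1,\qquad\mathcal E=\{j\ne0\}.$$
Then
$$\mathbb E[e(mx)\mid p]=1_{p\mid m}\Big(1-\frac{|m|}{pL'}\Big)_+ .$$
Given $p$, the point $x$ thus has the admissible density $F_{L'}(px)$. The displayed expression vanishes when $|m|\ge N^3$. An integer $m$ with $0<|m|<N^3$ has at most six prime factors exceeding $P\ge N^{1/2}$. So $x$ is $6/|\mathcal P|$-biased, and $(p,x)$ is a test pair.

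We have $px\equiv\beta\pmod1$. The event $\mathcal E$ is independent of $\beta$ and has probability at least $1/2$. By (16),
$$\mathbb E\big[1_{\mathcal E}\,g_{n'}(px)\big]\gtrsim L/K^3. \tag{17}$$

**Step 3: the high harmonics.** We use the classical large sieve argument for well-spaced fractions. Fix $k\ge1$ and put $V=PL'/k$. Given $p$, the real variable $k\beta/p$ has density $\omega_{pL'/k}$. Since $V<pL'/k\le2V$, this density is at most
$$\Omega(\xi)=\min\Big(2V,\frac1{V\xi^2}\Big).$$
The function $\Omega$ is nonincreasing in $|\xi|$, and $\int_{\mathbb R}\Omega=O(1)$.

If $p\nmid k$, multiplication by $k$ permutes the nonzero residues modulo $p$. Hence
$$\begin{aligned}
\mathbb E\big[1_{\mathcal E}1_{p\nmid k}|\hat v_{n'}(kx)|\big]
&\le\frac1{|\mathcal P|P}\sum_{p\in\mathcal P}\sum_{l=1}^{p-1}\int_{\mathbb R}\big|\hat v_{n'}(l/p+\xi)\big|\,\Omega(\xi)\,d\xi\\
&=\frac1{|\mathcal P|P}\int_0^1|\hat v_{n'}(\xi)|\sum_{\alpha\in\mathcal F}\Omega(\xi-\alpha)\,d\xi,
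\end{aligned}$$
where $\mathcal F=\{l/p:p\in\mathcal P,\ l\in\mathbb Z,\ p\nmid l\}$. These fractions are distinct and at least $1/(4P^2)$ apart. Therefore
$$\sum_{\alpha\in\mathcal F}\Omega(\xi-\alpha)\le2\Omega(0)+4P^2\int_{\mathbb R}\Omega=O(V+P^2).$$
By (5), we conclude that
$$\mathbb E\big[1_{\mathcal E}1_{p\nmid k}|\hat v_{n'}(kx)|\big]\lesssim K\Big(\frac L{kP}+1\Big).$$
Summing over $Q<k\le Z$ with weight $1/k$ gives
$$\Sigma\lesssim\frac{KL}{QP}+K. \tag{18}$$

**Step 4: conclusion.** Apply Proposition 8 to $g_{n'}$, and insert (17) and (18). This yields
$$\frac L{K^3P}\ \lesssim\ K^r\frac NP\Big(\frac QP\Big)^{1/3}+K^{3r}+\frac{KL}{QP}. \tag{19}$$
Recall that $N=X^{32+30r}$ and $L\ge X^{28+24r}$. Our parameters therefore satisfy
$$\frac NL\le X^{4+6r},\qquad\Big(\frac QP\Big)^{1/3}=X^{-7-7r},\qquad\frac PL\le X^{-3-3r},\qquad Q=X^4 .$$
Dividing (19) by its left side gives
$$1\lesssim\Big(\frac KX\Big)^{3+r}+\Big(\frac KX\Big)^{3+3r}+\Big(\frac KX\Big)^4 .$$
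This is false for large $N$, because $K/X$ is a fixed negative power of $N$.

So (1) fails. For all sufficiently large $N$ there is an $x$ with $|A_x|>N/3+N^\eta/4$, and Theorem 1 follows. ∎

## References

1. N. Alon and D. J. Kleitman, *Sum-free subsets*, in *A Tribute to Paul Erdős*, Cambridge University Press, 1990, 13–26.
2. B. Bedert, *Large sum-free subsets of sets of integers via $L^1$-estimates for trigonometric series*, arXiv:2502.08624.
3. B. Bedert, *Polynomial bounds for the Chowla cosine problem*, arXiv:2509.05260.
4. J. Bourgain, *Estimates related to sumfree subsets of sets of integers*, Israel J. Math. 97 (1997), 71–92.
5. S. Eberhard, B. Green and F. Manners, *Sets of integers with no large sum-free subset*, Ann. of Math. 180 (2014), 621–652.
6. P. Erdős, *Extremal problems in number theory*, Proc. Sympos. Pure Math. 8, American Mathematical Society, 1965, 181–189.
7. D. Han and Q. Zhong, *The lower bound for sum-free subsets of sets of integers*, arXiv:2611.38923.
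8. O. Ramaré, *Rudin inequality, Chang theorem, primes and squares*, arXiv preprint, January 2025.
9. I. D. Shkredov and S. Yekhanin, *Sets with large additive energy and symmetric sets*, J. Combin. Theory Ser. A 118 (2011), 1086–1093.
10. T. Tao and V. H. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
11. X. Zhang, *A logarithmic saving in the sum-free subset problem*, arXiv:2611.31828.
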